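\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{booktabs}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\kv}{\kappa_{\vee}}
\newcommand{\Pe}{P_{\mathrm e}}

\title{\bf Capped Likelihood Weights Achieve the Optimal Error Exponent of P300 Spellers and of the Binary Symmetric Channel with Feedback at Every Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A P300 speller flashes groups of symbols and identifies the intended symbol from noisy electroencephalography (EEG) responses. We ask how small its error probability can be after a fixed number of flashes, when both the decoder and the adaptive choice of groups are optimized. On the exponential scale, this asks for the reliability function of a binary-input channel with feedback. That function has been studied since the 1960s and, to our knowledge, has remained unknown at low positive rates even for the binary symmetric channel. We determine it at every rate for symmetric binary-input channels and for a broad class of asymmetric ones, including channels with two outputs and Gaussian responses with ordered covariance matrices. The likelihood ratio is assumed positive and its logarithm square integrable. The answer is the sphere-packing exponent at high rates and a straight line at low rates. In particular, Berlekamp's 1964 bound for the binary symmetric channel is tight. The optimal schedule uses likelihood weights that are regularized by an entropy and a quadratic term, with a cap on the leading weight. It attains the same exponent when responses arrive with any fixed delay.
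\end{abstract}

\section{Introduction}

Brain-computer interfaces (BCIs) let people who cannot move or speak write by attention alone. In the P300 speller \citep{farwell1988}, the user attends to one symbol on a screen while groups of symbols flash. A flash containing that symbol tends to evoke a characteristic EEG response. Single responses are unreliable, so every selection takes many flashes, and accuracy must be bought with time.

Much of the statistical work on this trade-off improves the classifier. \citet{ma2026} add interactions between EEG channels to a sparse Bayesian regression. They compare methods by the character accuracy reached after a fixed number of flashes, and by the resulting throughput. Other work improves the flash groups, through error-correcting codes \citep{hill2009} or adaptive selection \citep{omar2011,kalika2017,zhou2023}. Both lines lead to the same question: given the target and non-target response distributions, what is the best accuracy that any speller can reach in $n$ flashes?

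For adaptive testing with a random stopping time, sharp first-order answers are available \citep{burnashev1976,nitinawarat2013,cohen2015}. A fixed budget is harder. With unrestricted groups, it is the problem of block coding with noiseless feedback. The best exponent of the error probability, as a function of the rate $R=n^{-1}\log M$ for $M$ symbols, is called the reliability function. It is at most the sphere-packing exponent, as shown by \citet{dobrushin1962} for symmetric channels and by \citet{augustin1978} and \citet{nakiboglu2019} for general discrete channels. For the binary symmetric channel (BSC), \citet{berlekamp1964} found the exponent at rate zero; see also \citet{burnashev2022}. He also bounded the function from above by the tangent from that point to the sphere-packing curve. \citet{zigangirov1970} modified the scheme of \citet{horstein1963} to attain the zero-rate value, and to attain the sphere-packing exponent on an interval extending below the usual critical rate. \citet{burnashev1988} enlarged this interval, and \citet{dyachkov1975} and \citet{nakiboglu2012} treated other channels.

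Despite this progress, we know of no result that closes the gap at low positive rates, even for the BSC. The analogous problem for a worst-case fraction of errors was settled by \citet{berlekamp1964} and \citet{zigangirov1976}. Their solution does not control the probability of error under random noise.

In this paper, we close the gap. Theorem~\ref{thm:main} gives the reliability function at every rate for all response distributions satisfying a one-sidedness condition. The condition covers the BSC, the binary-input Gaussian channel, and Gaussian responses in which the target flash adds covariance between EEG channels. Without the condition, the theorem gives upper and lower bounds of the same form.

The main new ingredient is the schedule. First, a single weighting of the symbols is optimal both when many symbols remain plausible and when only a few do. Second, the schedule needs feedback only once per block of flashes, so it tolerates the latency of the P300 response. Tilting the likelihood is Zigangirov's idea. Capped weights and hybrid regularizers are familiar from online learning \citep{herbster2001,bubeck2018}, and steering by a smoothed potential is familiar from differential games \citep{krasovskii1988}. Our converse adapts the arguments of Berlekamp, \citet{sgb1967} and Augustin, and is proved in full. Berlekamp's thesis also treats rate zero for channels other than the BSC, and our claim of novelty concerns positive rates.

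\section{Model and Motivation}

\subsection{Model}

The user's symbol $\theta$ is uniform on $\{1,\dots,M\}$, with $M\ge2$. A symbol may be a character, a word or a whole message. At time $t=1,\dots,n$ the speller flashes a set $A_t\subset\{1,\dots,M\}$, chosen from the earlier responses. Given $\theta$ and the past, the response $Y_t$ has density $w_1$ if $\theta\in A_t$ and $w_0$ otherwise. It may be a raw EEG segment, a classifier score or a binary decision.

Throughout, $w_0$ and $w_1$ are positive densities of two distinct laws with respect to a common measure. We assume that $h=\log(w_1/w_0)$ has a finite second moment under both. Logarithms are natural.

Let $L_j(y^t)$ be the likelihood of symbol $j$ after $t$ flashes, and put $X_j=\log L_j$. Write $L_{(1)}\ge L_{(2)}\ge\cdots$ for the ordered likelihoods. The best decoder selects a most likely symbol, so the smallest possible error probability is
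\begin{equation}\label{eq:pe}
\Pe(n,M)=\inf_{\text{schedules}}\ \frac1M\int\sum_{j\ge2}L_{(j)}(y^n).
\end{equation}
Randomized schedules are mixtures of deterministic ones and do no better. Equivalently, $\Pe(n,M)$ is the optimal error probability of a length-$n$ feedback code with $M$ messages on the channel $x\mapsto w_x$, $x\in\{0,1\}$.

\subsection{Motivations and challenges}

Two obstacles limit a schedule. When many symbols are plausible, their total weight can be divided in any desired ratio, and the limit is the noise in the responses. When only a few are plausible, the weight cannot be divided freely. For example, any flash leaves two of three candidates on the same side.

The noise can move the posterior back and forth between these regimes. It can also produce mixed states, with a few strong candidates and a large crowd of weak ones. An optimal schedule must lose nothing in the mixed states and nothing in the transitions.

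\section{Method}

\subsection{The optimal error exponent}

The first obstacle is measured by Gallager's function
\begin{equation}\label{eq:E0}
E_0(\rho)=-\log\min_{0\le P\le1}\int\{Pw_1^s+(1-P)w_0^s\}^{1/s},\qquad s=\frac1{1+\rho},\quad \rho\ge0 .
\end{equation}
The sphere-packing exponent is $E_{\rm sp}(R)=\sup_{\rho>0}\{E_0(\rho)-\rho R\}$.

The second obstacle is described by
\[
\kappa(a)=-\log\int w_1^aw_0^{1-a},\qquad \kv(a)=\max\{\kappa(a),\kappa(1-a)\},\qquad 0\le a\le1 .
\]
The function $\kappa$ is continuous and strictly concave, and vanishes at $0$ and $1$. Let $a_*$ be its maximizer and put $c_*=\min(a_*,1-a_*)$. Let $\hat\kappa$ be the least concave majorant of $\kv$. For a probability vector $g$ of any finite length, write $g(A)=\sum_{j\in A}g_j$ and $g_{\max}=\max_jg_j$, and set
\[
J(g)=\max_A\kappa\{g(A)\},\qquad J_c=\inf_{g_{\max}\le c}J(g).
\]
Thus $J(g)$ is the value of the best flash when the candidates have weights $g$. Merging two entries cannot increase $J$, so vectors with at most $2/c+1$ entries suffice for $J_c$. Finally, define
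\[
E_-=J_{c_*},\qquad E_+=\inf_{g_{\max}\le c_*}\max\{J(g),\hat\kappa(g_{\max})\},
\]
\[
\cE(R;e)=\sup_{\rho>0}\big[\min\{E_0(\rho),e\}-\rho R\big].
\]

\begin{definition}
The pair $(w_0,w_1)$ is one-sided if $\kappa(a)-\kappa(1-a)$ does not change sign on $[0,1/2]$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n,M\to\infty$ with $n^{-1}\log M\to R\in[0,\infty)$. Then
\begin{equation}\label{eq:main}
\cE(R;E_-)\le\liminf\frac{-\log \Pe(n,M)}{n}\le\limsup\frac{-\log \Pe(n,M)}{n}\le\cE(R;E_+).
\end{equation}
If the pair is one-sided, then $E_-=E_+$, and the reliability function is
\[
E(R)=\lim\frac{-\log \Pe(n,M)}{n}=\sup_{\rho>0}\big[\min\{E_0(\rho),E_-\}-\rho R\big].
\]
The same statements hold if every response reaches the scheduler with a fixed delay.
\end{theorem}

So the two obstacles do not compound: for each $\rho$, only the worse one matters. For any pair, one-sided or not, \eqref{eq:main} shows that the reliability function equals $E_{\rm sp}(R)$ whenever the supremum defining $E_{\rm sp}(R)$ is attained at some $\rho$ with $E_0(\rho)\le E_-$.

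Call the pair \emph{symmetric} if a measure-preserving involution of the response space exchanges $w_0$ and $w_1$.

\begin{proposition}\label{prop:examples}
The pair is one-sided in each of the following cases: it is symmetric; the response takes two values; or the responses are multivariate normal with covariances $\Sigma_0,\Sigma_1$ whose difference is semidefinite. Moreover, if $\kappa(1/2)\ge\kv(1/3)$, then $E_-=\kv(1/3)$.
\end{proposition}

\begin{corollary}\label{cor:sym}
For a symmetric pair, let $\rho_*$ solve $E_0(\rho_*)=\kappa(1/3)$ and put $R_*=E_0'(\rho_*)$. Then
\[
E(R)=\begin{cases}\kappa(1/3)-\rho_*R,&0\le R\le R_*,\\ E_{\rm sp}(R),&R\ge R_*.\end{cases}
\]
For the BSC with crossover probability $p\in(0,1/2)$ and $q=1-p$,
\[
\kappa(1/3)=-\log\big(p^{1/3}q^{2/3}+p^{2/3}q^{1/3}\big),\quad
E_0(\rho)=\rho\log2-(1+\rho)\log\big(p^{\frac1{1+\rho}}+q^{\frac1{1+\rho}}\big).
\]
\end{corollary}

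The two sides of \eqref{eq:main} are proved in Sections S1 and S2 of the Supplementary Materials. Section S3 proves the remaining statements.

\subsection{Capped likelihood weights}

\begin{definition}\label{def:potential}
Given a tilt $s\in(0,1)$, a cap $c\in(0,1/2]$ and a stiffness $\Lambda>0$, let
\[
\varphi(z)=\max_{u\ge0}\big\{uz-s^{-1}u\log u-\Lambda u^2\big\}.
\]
The potential of $X\in\mathbb R^M$ is
\begin{equation}\label{eq:potential}
\Phi(X)=\min_{1\le i\le M,\ \lambda\in\mathbb R,\ d\ge0}\Big\{\lambda+cd+\sum_{j=1}^M\varphi(z_j)\Big\},\qquad z_j=X_j-\lambda-d\,I(j=i).
\end{equation}
The capped likelihood weights are $g_j=\varphi'(z_j)$, evaluated at a minimizer $(i,\lambda,d)$.
\end{definition}

Small weights are nearly proportional to $L_j^s$, as in the tilted schemes that attain the sphere-packing exponent. Large weights are governed by the quadratic term. They move by only $O(1/\Lambda)$ per flash, so their effect on $\Phi$ is almost linear. The cap keeps the potential sensitive to the competitors of the leading symbol, which determine the error probability.

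\begin{proposition}\label{prop:potential}
The minimum in \eqref{eq:potential} is attained, and the following hold.
\begin{enumerate}
\item[(i)] The weights are positive and sum to one. If $d>0$, then $g_i=c$. If $d=0$, then $g_{\max}\le c$.
\item[(ii)] $\Phi(0)\le s^{-1}\log M$, and $\sum_{j\ge2}L_{(j)}\le\exp\{\Phi(X)+\Lambda\}$ when $L_j=e^{X_j}$.
\item[(iii)] For all real $z$ and $\delta$,
\[
\varphi(z+\delta)-\varphi(z)\le\min\Big\{\varphi'(z)\frac{e^{s\delta}-1}{s},\ \varphi'(z)\delta+\frac{\delta^2}{4\Lambda}\Big\}.
\]
\end{enumerate}
\end{proposition}

We will apply the first bound in (iii) to the crowd of weak candidates, and the second to the few strong ones.

\section{Schedule Computation}\label{sec:schedule}

\subsection{The flash rule}

Fix $\rho>0$, put $s=1/(1+\rho)$, and let $P$ attain the minimum in \eqref{eq:E0}. Fix also a block length $\ell\ge1$ and a threshold $\eta\in(0,1]$. At the start of each block, compute $(i,\lambda,d)$ and $g$ from the current log-likelihoods. Divide the symbols into a set $\cS$ and its complement $\cD$, called the pool. Take $\cS=\{i\}$ if $d>0$, and $\cS=\{j:g_j\ge\eta\}$ if $d=0$. Put $m=g(\cD)$. The next $\ell$ flashes are chosen as follows.

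\begin{enumerate}
\item[(a)] If $d>0$, flash $\ell$ times the set $A\in\{\cS,\cD\}$ with the larger value of $\kappa\{g(A)\}$.
\item[(b)] If $d=0$ and $m<c$, treat the pool as a single symbol of weight $m$. Among the sets that do not split the pool, flash $\ell$ times one that maximizes $\kappa\{g(A)\}$.
\item[(c)] If $d=0$ and $m\ge c$, choose $\cS_1\subset\cS$ such that $b=\{P-g(\cS_1)\}/m$ lies in $[0,1]$. Include $\cS_1$ in every flash and $\cS\setminus\cS_1$ in none. Give each pool symbol a flash pattern $x\in\{0,1\}^\ell$, so that the total weight of each pattern is within $\eta$ of $m\pi_b(x)$. Here $\pi_b$ is the law of $\ell$ independent Bernoulli$(b)$ variables.
\end{enumerate}

Step (c) is always possible. The partial sums of the weights in $\cS$ run from $0$ to $1-m$ in steps of at most $c\le m$, so one of them lies in $[P-m,P]$. For the patterns, list the pool and cut the list at the last partial sum not exceeding each cumulative target. Every pool weight is below $\eta$, so each pattern gets its target to within $\eta$.

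The rule rests on a dichotomy. Either the pool is heavy enough to correct the imbalance left by the strong candidates, or it is light enough to count as one more candidate.

\subsection{Parameter specification and error bound}

\begin{theorem}\label{thm:scheme}
Suppose that the response takes finitely many values and $|h|\le\bar h$. Let $M\ge2$, $\rho>0$ and $c\in(0,1/2]$, and let $n$ be a multiple of $\ell$. With $\Lambda=n^{2/3}$ and $\eta=n^{-1/3}$, the schedule above, followed by maximum likelihood decoding, has error probability at most
\[
M^\rho\exp\Big[-n\min\{E_0(\rho),\kv(c),J_c\}+2^{\ell+1}e^{\ell\bar h}n^{2/3}\Big].
\]
\end{theorem}

For Theorem~\ref{thm:main} we take $c=c_*$, for which $\kv(c)=\max\kappa\ge J_c=E_-$. Continuous responses are quantized. A delay is absorbed by a short pause after each block.

\section{P300 BCI Speller Analysis}

\subsection{Comparison with the row--column design}

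Suppose the responses are normal with a common covariance and means at Mahalanobis distance $\mu$. Then $\kappa(a)=a(1-a)\mu^2/2$ and $E_-=\mu^2/9$. Table~\ref{tab} compares designs for a keyboard of 36 characters.

\begin{table}[h]
\centering
\caption{Error exponent per flash for $M=36$ and Gaussian responses.}\label{tab}
\begin{tabular}{lcc}
\toprule
Design & Exponent & Ratio to row--column\\
\midrule
Repeated rows and columns & $\mu^2/48$ & 1\\
Best non-adaptive design & $9\mu^2/140$ & $108/35\approx3.1$\\
Best adaptive design & $\mu^2/9$ & $16/3\approx5.3$\\
\bottomrule
\end{tabular}
\end{table}

A non-adaptive design has exponent $\mu^2/8$ times the smallest fraction of flashes that separate two characters. This fraction is $2/12$ for rows and columns. It is at most $18/35$ in general, because a flash separates at most $324$ of the $630$ pairs, and cycling through all even splits attains this value. The last row is Berlekamp's zero-rate phenomenon. It follows from the proof of Theorem~\ref{thm:main}, which in the symmetric case applies to any fixed $M\ge3$.

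\subsection{The number of flashes for a large vocabulary}

The positive-rate formula is the relevant one when the speller selects among words or phrases.

\begin{corollary}\label{cor:budget}
Let the pair be one-sided and fix $\beta>0$. The least $n$ with $\Pe(n,M)\le M^{-\beta}$ satisfies
\[
\frac{n}{\log M}\longrightarrow\inf_{\rho>0}\frac{\rho+\beta}{\min\{E_0(\rho),E_-\}}\qquad(M\to\infty).
\]
\end{corollary}

For the Gaussian model, put $C=\mu^2/8$. With $Z$ standard normal,
\[
E_0(\rho)=C-\log\mathbb E\big[\cosh^{1+\rho}\{\mu Z/(2+2\rho)\}\big].
\]
As $\mu\to0$, we have $E_0(\rho)/C\to\rho/(1+\rho)$, while $E_-/C=8/9$. Hence $\rho_*\to8$ and
\[
\frac{E(xC)}{C}\longrightarrow\begin{cases}8/9-8x,&0\le x\le1/81,\\(1-\sqrt x)^2,&1/81\le x\le1.\end{cases}
\]
Without feedback, the second expression is attained only for $x\ge1/4$ \citep{gallager1968}.

\subsection{The value of channel interactions}

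The interaction features of \citet{ma2026} are motivated by a difference in connectivity between target and non-target responses. In a Gaussian model with mean difference $\delta$, this means $\Sigma_1\ne\Sigma_0$. With $\Sigma^{(a)}=a\Sigma_0+(1-a)\Sigma_1$,
\begin{equation}\label{eq:gauss}
\kappa(a)=\frac{a(1-a)}2\,\delta^\top\{\Sigma^{(a)}\}^{-1}\delta+\frac12\log\frac{|\Sigma^{(a)}|}{|\Sigma_0|^a|\Sigma_1|^{1-a}} .
\end{equation}
The second term is positive for $0<a<1$ whenever the covariances differ, even if the means agree. If the evoked response is random and independent of the background EEG, then $\Sigma_1-\Sigma_0$ is positive semidefinite. Theorem~\ref{thm:main} then gives the exact exponent. Applied to the full EEG segment, it bounds every classifier. Applied to the score distributions of one classifier, it gives the best exponent that any schedule can obtain from that classifier.

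\section{Discussions}

We have determined how fast the error of an optimally scheduled speller decays with the number of flashes, for vocabularies of any exponential size. Equivalently, we have found the feedback reliability function of one-sided binary-input channels, including the BSC and the binary-input Gaussian channel. The exponent is set by two quantities, Gallager's function and the difficulty of dividing a few candidates.

The result has limits. For pairs that are not one-sided, the bounds in \eqref{eq:main} may differ at low rates, by at most $E_+-E_-$. For channels with more than two inputs, the dichotomy of Section~\ref{sec:schedule} can fail, and we do not determine the reliability function. The remainder in Theorem~\ref{thm:scheme} is too large to give useful guarantees at the 180 flashes of a typical experiment.

The speller model is also idealized. It assumes known response laws, arbitrary flash groups and conditionally independent responses. Real P300 responses overlap, and they weaken when the target flashes often \citep{mayya2017}. Our schedule may flash the same group repeatedly, so it should be read as a benchmark. Finding the optimal exponent under a refractory constraint is a natural next problem.

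\section*{Supplementary Materials}

We use three elementary facts about $E_0$. It is continuous and nondecreasing, with $E_0(0)=0$. It increases to $\max\kappa$ as $\rho\to\infty$, because power means decrease to geometric means. Finally, $E_0(\rho)\le\rho\log2$, because the integrand in \eqref{eq:E0} is at least $P^{1/s}w_1+(1-P)^{1/s}w_0$. Since $E_-\le E_+\le\max\kappa$, it follows that $\cE(0;E_\pm)=E_\pm$.

\subsection*{S1\quad Achievability}

\begin{proof}[Proof of Proposition~\ref{prop:potential}]
The maximizer $u=\varphi'(z)>0$ solves $z=(1+\log u)/s+2\Lambda u$. Therefore
\[
0<\varphi''=\{1/(s\varphi')+2\Lambda\}^{-1}\le\min\{s\varphi',1/(2\Lambda)\}.
\]
The bound $\varphi''\le1/(2\Lambda)$ gives the second inequality in (iii). The bound $(\log\varphi')'\le s$ gives $\varphi'(z+t)\le\varphi'(z)e^{st}$ for $t\ge0$, and the reverse inequality for $t\le0$. Integrating from $0$ to $\delta$ gives the first inequality in (iii).

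We have $\varphi\ge0$, and $\varphi'(z)\to\infty$ as $z\to\infty$. The objective in \eqref{eq:potential} is at least $\lambda+cd+\varphi(X_j-\lambda)$ for any $j\ne i$. It is therefore coercive, and the minimum is attained.

Differentiating in $\lambda$ gives $\sum_jg_j=1$. If $d>0$, differentiating in $d$ gives $g_i=c$. If $d=0$, then $(j,\lambda,0)$ is a minimizer for every $j$, and the right derivative in $d$ gives $g_j\le c$. This proves (i).

Dropping the quadratic term shows that $\varphi(z)\le e^{sz-1}/s$. Taking $d=0$ and $\lambda=(\log M-1)/s$ gives $\Phi(0)\le s^{-1}\log M$. Next, put $p_i=0$ and $p_j=L_j/\sum_{k\ne i}L_k$ for $j\ne i$. Using $u=p_j$ in the definition of $\varphi(z_j)$, together with $cd\ge0$ and $s<1$, we obtain
\[
\Phi(X)\ge\sum_jp_jX_j-\sum_jp_j\log p_j-\Lambda=\log\sum_{j\ne i}L_j-\Lambda .
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
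Use counting measure on the responses, and put $e=\min\{E_0(\rho),\kv(c),J_c\}$. Consider one block, with responses $y=(y_1,\dots,y_\ell)$. Let $\Delta_j(y)$ be the increment of $X_j$ over the block. Any two increments differ by at most $\ell\bar h$. Define
\[
\zeta(y)=\frac1s\log\sum_{j\in\cD}\frac{g_j}{m}e^{s\Delta_j(y)},
\]
with $\zeta=\Delta_1$ if the pool is empty. Then $|\Delta_j-\zeta|\le\ell\bar h$ for all $j$. Evaluating the objective for $X+\Delta$ at $(i,\lambda+\zeta,d)$ gives
\[
\Phi(X+\Delta)-\Phi(X)\le\zeta+\sum_j\{\varphi(z_j+\Delta_j-\zeta)-\varphi(z_j)\}.
\]
By the first bound in Proposition~\ref{prop:potential}(iii) and the choice of $\zeta$, the terms with $j\in\cD$ have a nonpositive sum. Apply the second bound to the at most $1/\eta$ terms with $j\in\cS$. Since $g(\cS)=1-m$,
\begin{equation}\label{eq:step}
\Phi(X+\Delta)-\Phi(X)\le T(y)+\frac{\ell^2\bar h^2}{4\Lambda\eta},\qquad T(y)=m\zeta(y)+\sum_{j\in\cS}g_j\Delta_j(y).
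\end{equation}

In cases (a) and (b), all pool symbols have the same increment. With $a=g(A)$, this gives
\[
e^{T(y)}=\prod_{t=1}^\ell w_1(y_t)^aw_0(y_t)^{1-a},\qquad\sum_ye^{T(y)}=e^{-\ell\kappa(a)} .
\]
In case (a), $g_i=c$, so $\kappa(a)=\kv(c)\ge e$. In case (b), the merged weight vector has all entries at most $c$, so $\kappa(a)\ge J_c\ge e$.

In case (c), the normalized pattern weights differ from $\pi_b$ by at most $2^\ell\eta/m$ in $\ell^1$ norm. For fixed $y$, the numbers $\prod_tw_{x_t}(y_t)^s$, $x\in\{0,1\}^\ell$, lie within a factor $e^{s\ell\bar h}$ of one another. Hence
\[
e^{s\zeta(y)}\le\Big\{1+\frac{2^\ell\eta}{m}(e^{s\ell\bar h}-1)\Big\}\prod_{t=1}^\ell\{bw_1(y_t)^s+(1-b)w_0(y_t)^s\}.
\]
Put $a=g(\cS_1)$, so that $a+mb=P$. Concavity of the logarithm gives, at each $y_t$,
\[
a\log w_1^s+(1-m-a)\log w_0^s+m\log\{bw_1^s+(1-b)w_0^s\}\le\log\{Pw_1^s+(1-P)w_0^s\}.
\]
Since $(e^{s\ell\bar h}-1)/s\le e^{\ell\bar h}$ for $s\le1$, we conclude that
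\[
T(y)\le\frac1s\sum_{t=1}^\ell\log\{Pw_1(y_t)^s+(1-P)w_0(y_t)^s\}+2^\ell\eta e^{\ell\bar h}.
\]
Thus $\sum_ye^{T(y)}\le\exp\{-\ell E_0(\rho)+2^\ell\eta e^{\ell\bar h}\}$.

We have $\eta=1/(\Lambda\eta)=n^{-1/3}$ and $\ell^2\bar h^2/4\le e^{\ell\bar h}$. In all three cases, \eqref{eq:step} therefore yields
\[
\sum_ye^{\Phi(X+\Delta(y))}\le e^{\Phi(X)}\exp\{-\ell e+(2^\ell+1)e^{\ell\bar h}n^{-1/3}\}.
\]
Iterate over the $n/\ell$ blocks and apply Proposition~\ref{prop:potential}(ii). The error probability is at most
\[
M^{1/s-1}\exp\{-ne+(2^\ell+1)e^{\ell\bar h}n^{2/3}+\Lambda\}.
\]
As $1/s-1=\rho$ and $2^\ell+2\le2^{\ell+1}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:main}]
Quantize $h$ by nested finite partitions of the line that generate the Borel sets, and discard null cells. Each quantized channel has positive transition probabilities. Under $w_0$, the quantized likelihood ratios form a martingale that converges to $e^h$ in $L^1$. By Jensen's inequality and uniform integrability, the quantized versions of $\kappa(a)$ and $E_0(\rho)$ increase to $\kappa(a)$ and $E_0(\rho)$. The convergence of $\kappa$ is uniform by Dini's theorem. With the cap held at $c=c_*$, the quantized versions of $\kv(c)$ and $J_c$ therefore converge too.

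Fix $\rho>0$ and $\varepsilon>0$. Choose a quantization for which the minimum in Theorem~\ref{thm:scheme} is at least $\min\{E_0(\rho),E_-\}-\varepsilon$. If responses are delayed by $D\ge0$ flashes, insert $D$ empty flashes after each block and ignore their responses. This leaves $\ell\lfloor n/(\ell+D)\rfloor$ useful flashes, so
\[
\liminf\frac{-\log\Pe(n,M)}{n}\ge\frac{\ell}{\ell+D}\big[\min\{E_0(\rho),E_-\}-\varepsilon\big]-\rho R .
\]
Let $\ell\to\infty$ and $\varepsilon\to0$, and take the supremum over $\rho$.
\end{proof}

\subsection*{S2\quad Converse}

A delay only restricts the schedule, so we assume there is none. Fix a probability vector $g$ with $k$ entries and $\gamma=g_{\max}\le1/2$, and put
\[
e=\max\{J(g),\hat\kappa(\gamma)\}>0 .
\]
We show that the upper limit in \eqref{eq:main} is at most $\cE(R;e)$. This suffices, because $\cE(R;\cdot)$ is continuous.

Let $\epsilon_k(n)$ be the infimum of $\int L_{(2)}(y^n)$ over all schedules for $k$ symbols. Constants denoted by $C$ do not depend on $n$ or on the schedule.

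\begin{lemma}\label{lem:few}
For all $n\ge0$, $\epsilon_k(n)\ge\frac12\exp(-ne-C\sqrt n)$.
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. The function $\hat\kappa$ is concave and symmetric about $1/2$. It therefore has a supporting line $\alpha+\sigma a$ at $\gamma$ with $\sigma\ge0$. This line lies above $\kappa(a)$ and $\kappa(1-a)$ on $[0,1]$, and it satisfies $\alpha\ge0$ and $\alpha+\sigma\gamma\le e$.

Let $v_a=e^{\kappa(a)}w_1^aw_0^{1-a}$. Its Kullback--Leibler divergences are
\[
\mathrm{KL}(v_a\|w_0)=\kappa(a)-a\kappa'(a),\qquad\mathrm{KL}(v_a\|w_1)=\kappa(a)+(1-a)\kappa'(a).
\]
Let $a$ maximize $\kappa(a)-\sigma a$. Either $\kappa'(a)=\sigma$, or $a=0$ and $\kappa'(0)\le\sigma$. In both cases the two divergences are at most $\alpha$ and $\alpha+\sigma$, respectively. The same argument applies with $w_0$ and $w_1$ exchanged. So for each $(x,x')\in\{0,1\}^2$ there is a density $v^{x,x'}$ with
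\begin{equation}\label{eq:test}
\mathrm{KL}(v^{x,x'}\|w_x)\le\alpha+\sigma,\qquad\mathrm{KL}(v^{x,x'}\|w_{x'})\le\alpha ,
\end{equation}
where $v^{x,x}=w_x$.

Given a schedule, define a density $Q$ for the responses in two phases. Let $\tau\le n$ be the first $t\ge0$ at which the gap between the two largest log-likelihoods is at least $\sigma(n-t)$. Up to time $\tau$, draw $Y_t$ from $v_{g(A_t)}$. Let $i$ and $j$ be the leader and the runner-up at time $\tau$. After $\tau$, draw $Y_t$ from $v^{x,x'}$ with $x=I(i\in A_t)$ and $x'=I(j\in A_t)$.

Put $r=n-\tau$ and $H=\max_t|h(Y_t)|$. One flash changes the gap by at most $H$, so
\[
\sigma r\le X_i(\tau)-X_j(\tau)\le\sigma r+\sigma+H .
\]
By the definition of the first phase,
\[
\log Q(Y^\tau)-\tau e\le\log Q(Y^\tau)-\sum_{t\le\tau}\kappa\{g(A_t)\}=\sum_{u=1}^kg_uX_u(\tau)\le X_j(\tau)+\gamma\{X_i(\tau)-X_j(\tau)\}.
\]
Consequently both $X_j(\tau)$ and $X_i(\tau)-\sigma r$ are at least
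\[
\log Q(Y^\tau)-\tau e-\gamma\sigma r-\sigma-H .
\]
By \eqref{eq:test}, each flash of the second phase lowers $X_j-\log Q$ by at most $\alpha$ in conditional mean. It lowers $X_i-\log Q$ by at most $\alpha+\sigma$ in conditional mean.

Only finitely many test densities are used. Each is bounded by a multiple of $w_0+w_1$, so $h$ has a finite second moment under each. By Chebyshev's inequality, $H$ and the two martingale fluctuations are at most $C\sqrt n$ with $Q$-probability at least $1/2$. On this event,
\[
\min\{X_i(n),X_j(n)\}\ge\log Q(Y^n)-\tau e-(\alpha+\gamma\sigma)r-C\sqrt n\ge\log Q(Y^n)-ne-C\sqrt n .
\]
The left side is at most $\log L_{(2)}$. Integrating over the event proves the lemma.
\end{proof}

The next lemma is the list-decoding argument of \citet{sgb1967}, which allows feedback. For a given schedule, let $\Pi_t=M^{-1}\int\sum_{j\ge k}L_{(j)}(y^t)$. This is the probability that $\theta$ is not among the $k-1$ most likely symbols at time $t$.

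\begin{lemma}\label{lem:split}
For $M\ge k$ and $0\le t\le n$, every schedule has error probability at least $\Pi_t\,\epsilon_k(n-t)/k$.
\end{lemma}

\begin{proof}
Given $y^t$, rank the symbols and form $\lfloor M/k\rfloor$ consecutive groups of size $k$. Every member of group $u$ has likelihood at least $L_{(uk)}(y^t)$. The remaining flashes, restricted to this group, form a schedule for $k$ symbols. So the second largest final likelihood in the group integrates, over the remaining responses, to at least $L_{(uk)}(y^t)\epsilon_k(n-t)$.

The sum in \eqref{eq:pe} is at least the sum of these second largest likelihoods over the groups. It remains to note that $k\sum_uL_{(uk)}\ge\sum_{j\ge k}L_{(j)}$.
\end{proof}

Since $\Pi_0=(M-k+1)/M$, the two lemmas with $t=0$ prove the converse for $R=0$, and also for fixed $M\ge k$. For $R>0$, we combine Augustin's subblock method with a switch to Lemma~\ref{lem:few} at a time that depends on the responses.

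\begin{proof}[Proof of the upper bound in \eqref{eq:main} for $R>0$]
Fix $0<R'<R$, and put $E'=\cE(R';e)\ge0$ and
\[
\bar\rho=\min\big[e/R',\ \sup\{\rho:E_0(\rho)\le e\}\big]\in(0,\infty).
\]
By the continuity and monotonicity of $E_0$,
\begin{equation}\label{eq:rhobar}
E_0(\rho)-\rho R'\le E'\quad(0<\rho\le\bar\rho),\qquad e-\bar\rho R'\le E' .
\end{equation}

\emph{Tilted channels.} For $\rho>0$, let $P$ attain the minimum in \eqref{eq:E0}. Define the densities
\[
q_\rho=e^{E_0(\rho)}\{Pw_1^s+(1-P)w_0^s\}^{1/s},\qquad u_{\rho,x}=w_x^sq_\rho^{1-s}/Z_{\rho,x},
\]
where $Z_{\rho,x}$ is the normalizing constant. The first-order condition for $P$ gives $Z_{\rho,x}\ge e^{-sE_0(\rho)}$ for $x=0,1$. Hence, pointwise,
\begin{equation}\label{eq:tilt}
\log\frac{u_{\rho,x}}{w_x}+\rho\log\frac{u_{\rho,x}}{q_\rho}=-(1+\rho)\log Z_{\rho,x}\le E_0(\rho).
\end{equation}
We call the first logarithm the \emph{cost} of a response and the second its \emph{information}. Under $u_{\rho,x}$, both have nonnegative means. So the mean information is at most $E_0(\rho)/\rho<1$. Both also have finite variances, because $|\log(w_x/q_\rho)|\le|h|+E_0(\rho)$ and $u_{\rho,x}$ is bounded by a multiple of $w_0+w_1$.

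\emph{An auxiliary experiment.} Let $\rho_j=j\bar\rho/G$ for $j=1,\dots,G$, and take a block length $B$ with $(\log G)/B<R-R'$. Fix a schedule and draw $\theta$ uniformly. In each block of $B$ flashes we select an index $j$, and draw the responses from $u_{\rho_j,x}$ with $x=I(\theta\in A_t)$.

Given $\theta$ and the past, let $r_j\in[0,1)$ be the mean information per flash that index $j$ would produce in the coming block. By \eqref{eq:tilt}, its mean cost per flash is at most $E_0(\rho_j)-\rho_jr_j$. Select the index as follows, writing $r$ and $\chi$ for the resulting mean information and mean cost per flash.
\begin{itemize}
\item If $r_1\le R'$, take $j=1$. Then $r\le R'$ and $\chi\le E_0(\rho_1)\le\rho_1$.
\item If $r_j>R'$ for all $j$, take $j=G$. Then $\chi\le E'-\bar\rho(r-R')$ by \eqref{eq:rhobar}.
\item Otherwise $r_j>R'\ge r_{j+1}$ for some $j$. Randomize between $j$ and $j+1$ so that $r=R'$. Then $\chi\le E_0(\rho_{j+1})-\rho_jR'\le E'+\rho_1$, since $R'<r_j<1$.
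\end{itemize}
In all cases,
\begin{equation}\label{eq:block}
\chi+\bar\rho(r-R')^+\le E'+\rho_1 .
\end{equation}

\emph{The switching time.} At a block boundary $t$, let $I_t$ and $K_t$ be the accumulated information and cost. Let $\bar I_t$ and $\bar K_t$ be the corresponding sums of $Br$ and $B\chi$ over the blocks. Let $T\le n$ be the last boundary with $\bar I_T\le nR'$. Either $T>n-B$ or $\bar I_T>nR'-B$. In both cases, the sum of $B(r-R')^+$ over the blocks up to $T$ is at least $(n-T)R'-B(1+R')$. Summing \eqref{eq:block} and using the second part of \eqref{eq:rhobar}, we get
\[
\bar K_T+(n-T)e\le n(E'+\rho_1)+C .
\]
The martingales $I-\bar I$ and $K-\bar K$ have increments of bounded conditional variance. By Doob's maximal inequality, with probability at least $1/2$ the inequalities
\begin{equation}\label{eq:good}
I_t\le nR'+C\sqrt n,\qquad K_t\le n(E'+\rho_1)-(n-t)e+C\sqrt n
\end{equation}
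hold at $t=T$. Hence there are a fixed $t$ and a fixed sequence of indices for the first $t/B$ blocks such that, with probability at least
\[
p_n=\{2(n+1)G^{n/B}\}^{-1},
\]
this sequence is selected and \eqref{eq:good} holds at $t$.

\emph{Change of measure.} Let $U_\theta(y^t)$ and $Q(y^t)$ be the products of the densities $u$ and $q$ along this fixed sequence. Then $Q$ is a probability density that does not depend on $\theta$, and
\[
I_t=\log(U_\theta/Q),\qquad K_t=\log(U_\theta/L_\theta).
\]
Let $\cB$ be the set of pairs $(\theta,y^t)$ satisfying \eqref{eq:good}. Selection probabilities are at most one, so $\cB$ has mass at least $p_n$ under the joint density $U_\theta(y^t)/M$.

By the first inequality in \eqref{eq:good}, the part of $\cB$ on which $\theta$ is among the $k-1$ most likely symbols has mass at most $(k-1)e^{nR'+C\sqrt n}/M$. By the choice of $B$, this is below $p_n/2$ for large $n$. On the rest of $\cB$, the second inequality in \eqref{eq:good} gives
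\[
\Pi_t\ge\tfrac12p_n\exp\{-n(E'+\rho_1)+(n-t)e-C\sqrt n\}.
\]
Lemmas~\ref{lem:few} and~\ref{lem:split} now show, uniformly over schedules, that
\[
\limsup\frac{-\log\Pe(n,M)}{n}\le\cE(R';e)+\frac{\bar\rho}{G}+\frac{\log G}{B}.
\]
Let $B\to\infty$, then $G\to\infty$, and then $R'\uparrow R$. The function $\cE(\cdot\,;e)$ is finite and convex, hence continuous at $R>0$. This completes the proof.
\end{proof}

\subsection*{S3\quad Evaluation of the exponent}

\begin{proof}[Proof that $E_-=E_+$ for one-sided pairs]
Exchanging $w_0$ and $w_1$ if necessary, assume that $\kappa(a)\ge\kappa(1-a)$ on $[0,1/2]$. Then $c_*=a_*$. For $\gamma\in(0,a_*]$, the tangent to $\kappa$ at $\gamma$ is nondecreasing and lies above $\kappa$. It also lies above $\kappa(1-a)$: for $a\le1/2$ by assumption, and for $a\ge1/2$ because $1-a\le a$. Thus $\hat\kappa(\gamma)=\kappa(\gamma)$. If $g_{\max}\le c_*$, it follows that $\hat\kappa(g_{\max})=\kappa(g_{\max})\le J(g)$. This gives $E_+=E_-$ and completes the proof of Theorem~\ref{thm:main}.
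\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
For a symmetric pair, $\kappa(a)=\kappa(1-a)$.

For a response with two values,
\[
e^{-\kappa(a)}-e^{-\kappa(1-a)}=2\sum_y\sqrt{w_0(y)w_1(y)}\,\sinh\{(a-\tfrac12)h(y)\}.
\]
For $a>1/2$ the two terms have opposite signs. Their ratio is monotone in $a$, because $x\coth x$ is increasing for $x>0$. The sum vanishes at $a=1$, so it keeps one sign on $[1/2,1]$.

In the normal case, we may take $\Sigma_0=I$ and $\Sigma_1=\mathrm{diag}(e^{t_j})$ with $t_j\ge0$. Let $a\in[1/2,1)$. The first term of \eqref{eq:gauss} is at least as large at $a$ as at $1-a$, since $\Sigma^{(a)}\preceq\Sigma^{(1-a)}$. Through the second term, coordinate $j$ contributes $f(t_j)/2$ to $\kappa(a)-\kappa(1-a)$, where
\[
f(t)=\log\{a+(1-a)e^t\}-\log(1-a+ae^t)+(2a-1)t .
\]
With $u=\log\{a/(1-a)\}$, we have $f(0)=0$ and
\[
f'(t)=\tanh(u/2)-\frac{\sinh u}{\cosh u+\cosh t}\ge0 .
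\]
Hence $\kappa(a)\ge\kappa(1-a)$, and the pair is one-sided.

Finally, suppose that $\kappa(1/2)\ge\kv(1/3)$. By strict concavity $c_*\ge1/3$, so the vector $(1/3,1/3,1/3)$ shows that $E_-\le\kv(1/3)$. Conversely, any $g$ with $g_{\max}\le1/2$ has a subset of weight $a\in[1/3,1/2]$. To find one, take an entry of size at least $1/3$ if there is one. Otherwise add entries until the sum reaches $1/3$, and pass to the complement if needed. Concavity gives $\kappa(a)\ge\kappa(1/3)$ and $\kappa(1-a)\ge\kappa(2/3)$. Thus $J(g)\ge\kv(1/3)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:sym} and~\ref{cor:budget}]
For a symmetric pair, $E_-=\kappa(1/3)$ by Proposition~\ref{prop:examples}. The integrand in \eqref{eq:E0} is convex in $P$, so $P=1/2$ is optimal by symmetry. Hence $E_0$ is smooth and concave \citep[Section 5.6]{gallager1968}, and it increases strictly to $\kappa(1/2)>\kappa(1/3)$. Therefore $E(R)=\max_{0\le\rho\le\rho_*}\{E_0(\rho)-\rho R\}$, which is Corollary~\ref{cor:sym}.

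For Corollary~\ref{cor:budget}, take $n=\lfloor x\log M\rfloor$ with $x>0$. By Theorem~\ref{thm:main},
\[
\frac{-\log\Pe(n,M)}{\log M}\longrightarrow\max_{\rho\ge0}\big[x\min\{E_0(\rho),E_-\}-\rho\big].
\]
This limit exceeds $\beta$ when $x$ is above the stated infimum, and is less than $\beta$ when $x$ is below it. Since $\Pe(n,M)$ is nonincreasing in $n$, the corollary follows.
\end{proof}

\end{document}
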